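# The Darboux integrable equations $u_{xy}=F(x,y,u,u_x,u_y)$: a solution of Goursat's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the analytic Darboux integrable equations $u_{xy}=F(x,y,u,u_x,u_y)$ near generic points, with no bound on the orders of their integrals. There are nine types, including two infinite series that appear to be new. The proof reduces the problem to classifying curves in a Lie algebra whose osculating spaces are subalgebras. We also extend the Anderson–Fels theorem on Bäcklund transformations to the wave equation to integrals of any common order.

## 1. Introduction

Consider the equation
$$u_{xy}=F(x,y,u,u_x,u_y).\tag{1}$$
Write $u_i=\partial_x^iu$ and $\bar u_j=\partial_y^ju$, and let $D_x,D_y$ be the total derivatives modulo (1). The equation is *Darboux integrable* if there are functions $I(x,y,u,u_1,\dots,u_m)$ and $J(x,y,u,\bar u_1,\dots,\bar u_n)$ with
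$$D_yI=D_xJ=0,\qquad I_{u_m}\neq0,\qquad J_{\bar u_n}\ne0 .$$
We take $m,n\geq 1$ minimal and call them the *orders*. Goursat's problem is to find all such equations up to the equivalences $(x,y,u)\mapsto(\tilde x(x),\tilde y(y),\tilde u(x,y,u))$ and $x\leftrightarrow y$.

Except where stated, functions are complex analytic. All statements are local and concern generic points, so we pass to smaller open sets without comment. Minimality of $m,n$ means that they cannot be lowered on a smaller open set.

### Known results

Darboux [D] described the linear equations. Goursat [Gou] solved the problem for $m,n\le2$ in 1899, and Vessiot [V] recovered his list using Lie groups. Gau [Ga], Gosse [Gos] and Lainé [L] studied higher orders.

Zhiber and Sokolov [ZS] announced a complete list in 2001. Kaptsov [K] observed that it omits Lainé's equations; see also [ZY]. Startsev found further omissions [S1, S2], most recently a family with both orders arbitrarily large [S3]. That paper, from August 2026, states that the problem is open.

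Anderson, Fels and Vassiliou [AFV] represented Darboux integrable systems as quotients by a Lie group, whose Lie algebra is called the *Vessiot algebra*. Ashley [As] used this to construct new equations (1). Anderson and Fels [AF1, Theorem 1.4] proved that an equation with $m=n=2$ has a Bäcklund transformation to the wave equation with one-dimensional fibres, provided its Vessiot algebra is not $\mathfrak{so}(3)$.

### Notation

For a curve $v$ in a vector space $W$, put $V_i(v)=\langle v,v',\dots,v^{(i-1)}\rangle$, with $V_i=0$ for $i\le0$. Call $v$ *full* if its values span $W$.

Let $v(x),w(y)$ be full curves in $W$, where $\dim W=p+q$ and $p,q\ge1$. Generically $v,\dots,v^{(p-1)},w,\dots,w^{(q-1)}$ is a basis. Let $\psi^*,\phi^*\in W^*$ be the coefficients of $v^{(p-1)}$ and $w^{(q-1)}$ in this basis. Define functions of $(x,y)$ by
$$A=-\psi^*(w^{(q)}),\qquad B=-\phi^*(v^{(p)}),\qquad \vartheta=\phi^*(w^{(q)}).$$

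In types 5–7 below, $p=q=r$ and $W$ carries a symplectic form $\omega$. The space $V_r(v)$ is Lagrangian, and $\omega(v^{(r-1)},v^{(r)})=1$. In types 5 and 7, $V_r(w)$ is also Lagrangian, and $\omega(w^{(r-1)},w^{(r)})=-1$. In type 6 we require only that $V_{r-1}(w)$ be isotropic.

For a graded Lie algebra $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2\oplus\cdots$ generated by $\mathfrak n_1$, put $\mathfrak d(\mathfrak n)=\mathbb CH\ltimes\mathfrak n$, where $H$ acts by $j$ on $\mathfrak n_j$. Let $\mathfrak h_{2r+1}$ be the Heisenberg algebra. Let $\mathfrak e_4$ be the Engel algebra, whose graded pieces have dimensions $2,1,1$.

### Results

**Theorem 1.** *Every Darboux integrable equation (1) is equivalent to one with $m\ge n$ of one of the following types.*

**Type 1** ($n=1$). The equation is $u_{xy}=R_x+R_uu_x$, with $t$ eliminated by $u_y=R(x,y,u,t)$. Here $R=\sum_{i=1}^m\beta_i(y,t)\rho_i(x,u)$, $R_t\neq0$, and $(\rho_i)$ is one of
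$$(f_1(x),\dots,f_m(x)),\qquad (u,f_1(x),\dots,f_{m-1}(x)),\qquad (1,u,u^2),$$
with the $f_i$ linearly independent.

**Type 2** ($m=n=2$). These are the equations classified by Goursat and Vessiot.

The remaining types have $m\ge3$ and $n\geq2$.

| Type | $(m,n)$ | Vessiot algebra |
|---|---|---|
| 3 | $(p,q+1)$ | $\mathbb C^{p+q}$ |
| 4 | $(p+1,q+1)$ | $\mathfrak d(\mathbb C^{p+q})$ |
| 5 | $(r+1,r+1)$ | $\mathfrak h_{2r+1}$ |
| 6 | $(r+2,r+1)$ | $\mathfrak d(\mathfrak h_{2r+1})$ |
| 7 | $(r+2,r+2)$ | $\mathfrak d(\mathfrak h_{2r+1}\oplus\mathbb C)$ |
| 8 | $(3,3)$ | $\mathfrak d(\mathfrak e_4)$ |
| 9 | $(3,3)$ | $\mathfrak{sl}_2\ltimes\mathbb C^2$ |

In types 5–9, $P$ and $Q$ are determined by the formulas for $u_x$ and $u_y$.

**Type 3.** $u_{xy}=(A_x/A)u_y+ABu$.

**Type 4.** $u_{xy}=(Be^{-u})_y-(Ae^u)_x$.

**Type 5.** $u_x=P^2,\quad u_y=Q^2,\quad u_{xy}=2APQ$.

**Type 6.** Let $\kappa=\omega(w^{(r-2)},w^{(r-1)})$ if $r\ge2$, and let $\kappa(y)$ be arbitrary if $r=1$. Put $C=B_y+\vartheta B$ and $E=(A-(\kappa C)_y+\kappa C\vartheta)/B$. Then
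$$u_x=P^2-2(\kappa C+Bu)P,\qquad u_y=E-\kappa Q^2-2u(Q-\vartheta),$$
$$u_{xy}=2(P-\kappa C-Bu)(A+\vartheta P-PQ)-2P\,D_y(\kappa C+Bu).$$

**Type 7.** Choose $f(x),\bar f(y)$ such that $(v,f)$ and $(w,\bar f)$ are full in $W\oplus\mathbb C$. Define $\ell(x,y)\in W^*$ by $\ell(v^{(i)})=f^{(i)}$ and $\ell(w^{(i)})=\bar f^{(i)}$ for $0\le i<r$. Put $\psi_0=\ell(v^{(r)})-f^{(r)}$ and $\phi_0=\ell(w^{(r)})-\bar f^{(r)}$. The form $\psi_0^2dx+\phi_0^2dy$ is closed; let $h$ be a primitive. Then
$$u_x=P^2,\qquad u_y=Q^2,\qquad u_{xy}=2PQ\left(A+\frac{(P-\psi_0)(Q-\phi_0)}{u-h}\right).$$

**Type 8.** $u_x=3P^2-2P^3$, $u_y=3Q^2-2Q^3$, and
$$u_{xy}=6PQ(1-P)(1-Q)\left(\frac{(1-P)Q}{x-u}+\frac{P(1-Q)}{y-u}\right).$$

**Type 9.** $3u_x=P+P^{-2}$, $3u_y=Q+Q^{-2}$, and
$$u_{xy}=\frac{(P-2P^{-2})(Q-2Q^{-2})}{9u}.$$

*Conversely, all these equations are Darboux integrable. In types 3–9 the orders and the Vessiot algebra are exactly as shown, so these types are mutually inequivalent.*

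The main new assertion is that the list is complete. For example, if $m,n\ge2$ and $|m-n|\ge2$, the equation must be of type 3 or 4. Different choices within one type may give equivalent equations.

Types 1–5, 8 and 9 consist of known families; see [D, ZS, S1, S2, S3]. Type 4 is the Moutard-type family of [S3]. Type 6 extends Lainé's equations to all orders. For $r=1$, $\kappa=0$, $v=(1,x)$ and $w=(1,y)$, the substitution $1/u=1/(y-x)-1/(y-z)$ gives his equation
$$z_{xy}=\Big(\frac1{z-x}+\frac1{z-y}\Big)z_xz_y+\frac{z_y\sqrt{z_x}}{z-x}.$$

The series 6 and 7 appear to be new, at least for $r\ge2$. As an example, take $v=(1,x,\dots,x^{2r-1})$, $w=v(-y)$, $f=-x^{2r}/r!$ and $\bar f=-y^{2r}/r!$. With $s=x+y$, type 7 becomes
$$u_{xy}=2\sqrt{u_x}\sqrt{u_y}\left(\frac rs+\frac{(\sqrt{u_x}-s^r)(\sqrt{u_y}-s^r)}{u-s^{2r+1}/(2r+1)}\right),\qquad m=n=r+2 .$$

**Theorem 2.** *A real or complex analytic Darboux integrable equation (1) with $m,n\ge3$ has a Bäcklund transformation with one-dimensional fibres to one with orders $(m-1,n-1)$. If $m=n\geq3$, a chain of $m-1$ such transformations joins it to the wave equation.*

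Thus the $\mathfrak{so}(3)$ exception of [AF1] has no analogue for $m=n\ge3$.

## 2. Reduction to curves in a Lie algebra

This section is a version of the quotient representation of [V, AFV] adapted to (1). We prove it directly.

A full curve has nonzero Wronskian, and its image in any quotient space is full. This gives:

**(GP)** If $v$ is full in $W$ and $S\subset W$ is a fixed subspace, then generically $\dim(V_i(v)+S)=\min(i+\dim S,\dim W)$.

Let $\mathfrak g$ be a Lie algebra of dimension $d$, with connected group $G$. For $1\le k<d$, call a curve $\xi(x)$ in $\mathfrak g$ *$k$-admissible* if its values generate $\mathfrak g$ and $V_1(\xi),\dots,V_k(\xi)$ are subalgebras.

If $a_0(x)\in G$ satisfies $a_0^{-1}a_0'=\sigma(x)\xi$, we call $\tilde\xi=\mathrm{Ad}_{a_0}\xi$ a *gauge transform* of $\xi$.

**Lemma 2.1.** *A gauge transform of a $k$-admissible curve is $k$-admissible, and $V_i(\tilde\xi)=\mathrm{Ad}_{a_0}V_i(\xi)$ for $i\le k+1$. Some gauge transform is full.*

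*Proof.* We have $\tilde\xi^{(i)}=\mathrm{Ad}_{a_0}\nabla^i\xi$ with $\nabla=\partial_x+\sigma\,\mathrm{ad}\,\xi$. The formula for $V_i$ follows, since $\mathrm{ad}\,\xi$ preserves $V_1,\dots,V_k$. Also $a_0'a_0^{-1}=\sigma\tilde\xi$. So if $\tilde\xi$ lay in a proper subalgebra, $\xi$ would lie in a fixed conjugate of it.

Now regard $\sigma$ as a differential indeterminate. Let $S$ be the span of the $\nabla^i\xi$ over the field of rational functions of $\sigma,\sigma',\dots$ with coefficients meromorphic in $x$. Let $b_j$ be its reduced echelon basis relative to a constant basis of $\mathfrak g$. Since $\nabla S\subset S$,
$$b_j'+\sigma[\xi,b_j]=\sigma\sum_ic_{ji}b_i ,$$
where the $c_{ji}$ are the pivot entries of $[\xi,b_j]$.

If $\sigma^{(p)}$, $p\ge0$, were the highest derivative occurring in the $b_j$, then $\sigma^{(p+1)}$ would occur in some $b_j'$ and in no other term. So the $b_j$ do not involve $\sigma$, and the identity gives $b_j'=0$ and $[\xi,b_j]\in S$. Thus $S$ is constant, contains every $\xi(x)$, and is stable under every $\mathrm{ad}\,\xi(x)$. Hence $S$ is the whole space.

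It follows that $\det(\xi,\nabla\xi,\dots,\nabla^{d-1}\xi)$ is a nonzero differential polynomial. Choose $\sigma(x)$ on which it does not vanish. ∎

A *datum* consists of a $k$-admissible curve $\xi(x)$ and an $l$-admissible curve $\eta(y)$ in a Lie algebra of dimension $d=k+l+1$. On the space of triples $(x,y,g)$ with $g\in G$, let $E_i$ be the right-invariant field of $\xi^{(i-1)}(x)$, and $\bar E_j$ the left-invariant field of $\eta^{(j-1)}(y)$. Then
$$[\partial_x,E_i]=E_{i+1},\qquad[\partial_y,\bar E_j]=\bar E_{j+1},$$
and each of $\partial_x,E_i$ commutes with each of $\partial_y,\bar E_j$.

The fields $E_1,\dots,E_k,\bar E_1,\dots,\bar E_l$ span an involutive distribution. At a generic point, either $E_{k+1}$ or $\bar E_{l+1}$ may be added to complete them to a frame of $G$. For full curves this follows from (GP) at $g=1$, and Lemma 2.1 gives the general case.

Let $U(x,y,g)$ be a first integral of this distribution with $d_gU\ne0$. It is unique up to replacement by a function of $x,y,U$. It is a local coordinate on the double coset space $\exp V_k(\xi)\backslash G/\exp V_l(\eta)$.

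**Proposition 2.2.** *There is a unique $F$ with $U_{xy}=F(x,y,U,U_x,U_y)$. The resulting equation (1) is Darboux integrable with orders $(k+1,l+1)$. Its solutions are*
$$u=U\big(x,y,a(x)^{-1}b(y)\big),\qquad a^{-1}a'\in\mathbb C\xi,\quad b^{-1}b'\in\mathbb C\eta.\tag2$$

*Proof.* Put $u_i=\partial_x^iU$ for $0\le i\le k$, and $\bar u_j=\partial_y^jU$ for $1\le j\le l$. The commutation rules give
$$E_au_i=0\ \ (a+i\le k),\qquad E_{k+1-i}u_i=\pm E_{k+1}U\ne0,\qquad \bar E_bu_i=0\ \ (b\le l),$$
and symmetrically for the $\bar u_j$. Hence $x,y,u,u_1,\dots,u_k,\bar u_1,\dots,\bar u_l$ are coordinates. The function $U_{xy}$ is killed by $E_a$ for $a<k$ and by $\bar E_b$ for $b<l$. So it is a function $F$ of $x,y,u,u_1,\bar u_1$. It follows that $\partial_yu_i=D_x^{i-1}F$ and $\partial_x\bar u_j=D_y^{j-1}F$.

For constant $s$, put $X_s=\partial_x+sE_1$. This field acts as $D_x$ on every coordinate except $u_k$. The function $\Phi=X_su_k$ is killed by $\bar E_1,\dots,\bar E_l$. So it depends only on $x,y,u,\dots,u_k,s$, and $\Phi_s\neq0$. Since $[\partial_y,X_s]=0$,
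$$D_y\Phi=X_s(D_x^{k-1}F)=D_x^kF\big|_{u_{k+1}=\Phi}.$$
Solving $u_{k+1}=\Phi$ for $s$ therefore gives an integral $I$ of order $k+1$. In the same way, $Y_t=\partial_y+t\bar E_1$ gives $J$.

An integral of order at most $k$ is killed by $\partial_y$ and $\bar E_1$. Since $\eta$ generates $\mathfrak g$, it depends only on $x$. So $I$ has minimal order, and likewise $J$.

Solutions of (1) have $I=s(x)$ and $J=t(y)$. They are therefore the integral surfaces of $g_x=s(x)\xi g$, $g_y=t(y)g\eta$, which gives (2). ∎

By (2), rescaling, reparametrising or gauge transforming $\xi$ and $\eta$ does not change the equivalence class of the equation.

**Proposition 2.3.** *Let (1) be Darboux integrable with orders $(k+1,l+1)$. There is a group $G$ of dimension $k+l+1$ and a local identification of the space $M$ of variables $(x,y,u,u_1,\dots,u_k,\bar u_1,\dots,\bar u_l)$ with $\{(x,y,g)\}$ under which (1) becomes*
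$$g_x=\alpha(x,I)\,g,\qquad g_y=g\,\beta(y,J).$$
*If $k\ge1$, then $\alpha\in\mathbb C\xi(x)$ for a $k$-admissible curve $\xi$, and $E_1,\dots,E_k$ kill $u$. The symmetric statement holds if $l\ge1$. In particular, if $k,l\ge1$, the equation comes from a datum.*

*Proof.* For constants $s,t$, consider the locus in the infinite prolongation of (1) where $I=s$, $J=t$, and $D_x^iI=D_y^iJ=0$ for all $i\ge1$. It is a copy of $M$, and $D_x,D_y$ are tangent to it. They restrict to commuting fields $X_s,Y_t$ on $M$. The first is independent of $t$, and the second is independent of $s$.

Subtract constants from $I,J$ so that $s=t=0$ is allowed, and straighten $X_0=\partial_x$, $Y_0=\partial_y$. Then $M=\{(x,y)\}\times\Sigma$ and
$$X_s=\partial_x+\alpha(x,s),\qquad Y_t=\partial_y+\beta(y,t),$$
where $\alpha,\beta$ are commuting families of vector fields on $\Sigma$.

Each family generates a Lie algebra that is transitive near a generic point. Otherwise a nonconstant function on $\Sigma$ would be killed by, say, every $Y_t$, and hence by $D_y$. It could not involve the $\bar u_j$, so it would be an integral of order at most $k$.

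A vector field that commutes with a transitive algebra and vanishes at one point vanishes identically. So both algebras are simply transitive. They are therefore the right- and left-invariant fields of a local Lie group structure on $\Sigma$.

Let $k\geq1$. Then $X_s-X_0$ is a multiple of $\partial_{u_k}$. Hence the $\alpha(x,s)$ span a line $\mathbb C\xi(x)$, and $\xi$ generates $\mathfrak g$. For $2\le i\le k$ we have $[\partial_{u_i},X_0]\equiv\partial_{u_{i-1}}$ modulo $\partial_{u_k}$. Therefore
$$\langle E_1,\dots,E_i\rangle=\langle\partial_{u_k},\dots,\partial_{u_{k-i+1}}\rangle\qquad(i\le k).$$
These distributions are involutive and kill $u$. ∎

The algebra $\mathfrak g$ is the Vessiot algebra; compare [AF2, §7.3]. Its invariance is also easy to see directly. By transitivity, any other minimal integral $\tilde I$ is a function of $x$ and $I$. So the vertical fields commuting with all $X_s$ are intrinsically defined, and their restrictions to a fibre $\Sigma$ form $\mathfrak g$.

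## 3. Classification of admissible curves

If $k\ge l$, then $d=k+l+1\le2k+1$. This inequality restricts $\mathfrak g$ to a short list.

**Theorem 3.** *Suppose $\mathfrak g$ has a $k$-admissible curve, where $2\le k<d\le2k+1$. Then $\mathfrak g$ is one of*
$$\mathbb C^d,\qquad\mathfrak d(\mathbb C^{d-1}),\qquad\mathfrak h_{2k+1},\qquad\mathfrak d(\mathfrak h_{2k-1}),\qquad\mathfrak d(\mathfrak h_{2k-1}\oplus\mathbb C),$$
*or else $k=2$ and $\mathfrak g$ is $\mathfrak d(\mathfrak e_4)$, $\mathfrak{sl}_2$ or $\mathfrak{sl}_2\ltimes\mathbb C^2$.*

We need three lemmas.

**Lemma 3.1.** *Let $v$ be full in $W$, and let $\omega\ne0$ be a constant skew form vanishing on every $V_r(v)$. Then $\operatorname{rank}\omega\ge2r$. If $\dim W=2r$, then $\omega$ is unique up to a factor.*

*Proof.* The image of $V_r(v)$ in $W/\ker\omega$ is isotropic of dimension $\min(r,\operatorname{rank}\omega)$. This proves the first claim. The second follows because every complex pencil of skew forms contains a nonzero degenerate form. ∎

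**Lemma 3.2.** *Up to a scalar factor, a generating curve in $\mathfrak d(\mathfrak n)$ has the form $\xi=\mathrm{Ad}_{a_0}H$ with $a_0(x)\in\exp\mathfrak n$. For any curve of this form, put $v=a_0^{-1}a_0'$.*

1. *$\xi$ generates, that is, is $1$-admissible, if and only if the component $v_1$ of $v$ is full in $\mathfrak n_1$.*
2. *For $k\ge2$, $\xi$ is $k$-admissible if and only if, in addition, $v=v_1$ and $V_{k-1}(v)$ is abelian.*

*For a $k$-admissible curve, $V_k(\xi)=\mathrm{Ad}_{a_0}(\mathbb CH+V_{k-1}(v))$.*

*Proof.* The group $\exp\mathfrak n$ acts simply transitively on $H+\mathfrak n$, which gives the form of $\xi$.

A subalgebra that surjects onto $\mathfrak d(\mathfrak n)/[\mathfrak n,\mathfrak n]$ is the whole algebra. In this quotient every subspace is a subalgebra, and $\xi'=-v_1$. This proves part 1.

We have $\xi^{(i)}=\mathrm{Ad}_{a_0}(\partial_x+\mathrm{ad}\,v)^iH$. The plane $\langle H,[H,v]\rangle$ is a subalgebra exactly when $v$ is homogeneous, that is, when $v=v_1$. Assume this. If $V_{i-1}(v)$ is abelian, the formula gives $V_{i+1}(\xi)=\mathrm{Ad}_{a_0}(\mathbb CH+V_i(v))$. By the grading, this is a subalgebra exactly when $V_i(v)$ is abelian. Induction on $i$ finishes the proof. ∎

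From now on write $e_i=\xi^{(i-1)}$ and $V_i=V_i(\xi)=\langle e_1,\dots,e_i\rangle$.

**Lemma 3.3.** *Let $\xi$ be full and $k$-admissible, with $d\le2k+1$ and $[\xi,\xi']=0$. Then $\mathfrak g$ is nilpotent.*

*Proof.* **Step 1: reduction to a simple algebra.** The operator $T=\mathrm{ad}\,\xi$ commutes with $T'$. If $T^dz(x)=0$, then differentiating $T^{d+1}z=0$ gives $T^{d+1}z'=0$, so $T^dz'=0$. Starting from $z=\xi$, fullness shows that $T$ is nilpotent.

In a solvable algebra the ad-nilpotent elements form the nilradical. So it suffices to prove that $\mathfrak g$ is solvable.

Suppose not, and replace $\mathfrak g$ by a simple quotient. This is not $\mathfrak{sl}_2$, which has no abelian plane. Let $N$ be the number of positive roots. Then $2N+2\le\dim\mathfrak g\le2k+1$, so $V_1,\dots,V_{N+1}$ are proper subalgebras.

A subalgebra consisting of nilpotent elements lies in the nilradical of a Borel subalgebra, so it has dimension at most $N$. Let $i$ be the largest index for which $V_i$ consists of nilpotent elements. Then $1\le i\le N$.

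**Step 2: each $V_b$ with $b\le i$ is an ideal of $V_{i+1}$.** We show by induction that, for $1\le a\le i$,
$$[e_b,e_c]\in V_{b+c-a-1}\qquad(b,c\le a+1).\tag{3}$$
This is clear for $a=1$. Assume it for some $a<i$. Then $\mathrm{ad}\,e_{a+1}$ preserves the flag $V_1\subset\dots\subset V_{a+1}$. It is nilpotent, so $[e_b,e_{a+1}]\in V_{b-1}$.

A section of a proper $V_t$ whose derivative lies in $V_t$ must lie in $V_{t-1}$. Apply this to $[e_b,e_c]$, whose derivative is $[e_{b+1},e_c]+[e_b,e_{c+1}]$. Descending induction on $b+c$ gives
$$[e_b,e_c]\in V_{b+c-a-2}\qquad(b,c\le a+1).$$
For $b\le a$ it follows that
$$[e_b,e_{a+2}]=[e_b,e_{a+1}]'-[e_{b+1},e_{a+1}]\in V_b.$$
Finally $[e_{a+1},e_{a+2}]\in V_{a+1}$, because $e_{a+1}$ acts nilpotently on the line $V_{a+2}/V_{a+1}$. This proves (3) for $a+1$. The case $a=i$ gives the claim.

In particular $V_{i+1}$ is solvable. Put $h=e_{i+1}$. By Lie's theorem and the maximality of $i$, the element $h$ is not nilpotent. Write
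$$[h,e_b]\equiv\nu_be_b\pmod{V_{b-1}}\qquad (b\le i+1),\qquad\nu_{i+1}=0.\tag4$$

**Step 3: $\nu_i\ne0$.** Let $\Pi_0$ and $\Pi$ be the projections onto the generalised eigenspaces of $\mathrm{ad}\,h$ for $0$ and for an eigenvalue $\lambda\ne0$. They are polynomials in $\mathrm{ad}\,h$, analytic at generic $x$. By Lie's theorem, $\operatorname{tr}(\mathrm{ad}\,z\cdot\Pi)=0$ for all $z\in V_i$.

Suppose $\nu_i=0$. Then $z=\Pi_0e_i$ lies in $e_i+V_{i-1}$, so $z'\in h+V_i$. Since $z$ lies in the generalised kernel of $\mathrm{ad}\,h$, the operator $\mathrm{ad}\,z$ commutes with $\Pi$. The identity $\Pi'=[[\Pi',\Pi],\Pi]$ then gives $\operatorname{tr}(\mathrm{ad}\,z\cdot\Pi')=0$. Differentiating $\operatorname{tr}(\mathrm{ad}\,z\cdot\Pi)=0$, we obtain
$$0=\operatorname{tr}(\mathrm{ad}\,h\cdot\Pi)=\lambda\operatorname{rank}\Pi,$$
a contradiction. So $\nu_i\neq0$. Since $[e_1,e_2]=0$, this also shows that $i\geq2$.

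**Step 4: $i<N$ is impossible.** In this case $V_{i+2}$ is a subalgebra. Put $f=e_{i+2}$ and write $[h,f]\equiv\mu f$ modulo $V_{i+1}$. Differentiating (4) gives
$$[f,e_b]\equiv c_be_{b+1}\pmod{V_b},\qquad c_b=\nu_b-\nu_{b+1}\qquad(b\le i).$$
The Jacobi identity for $h,f,e_b$, taken modulo $V_b$, reads $c_b(c_b+\mu)=0$. Since $c_i=\nu_i\ne0$, we get $\mu=-\nu_i$ and $c_b\in\{0,\nu_i\}$. So each $\nu_b$ with $b\le i$ is a positive integer multiple of $\nu_i$.

The trace of $\mathrm{ad}\,h$ on $V_{i+2}$ is therefore $\nu_1+\dots+\nu_{i-1}\ne0$. But $\nu_ih\in[f,e_i]+V_i$, so this trace is zero.

**Step 5: $i=N$ is impossible.** In this case $V_N=\mathrm{Ad}_{g(x)}\mathfrak u$, where $\mathfrak u$ is the nilradical of a fixed Borel subalgebra $\mathfrak b$ and $g(x_0)=1$. Put $\zeta=g^{-1}g'$. Then
$$\mathrm{Ad}_g^{-1}V_{N+1}=\mathfrak u+[\zeta,\mathfrak u].$$
By Step 2 this space normalises $\mathfrak u$, so it lies in $\mathfrak b=\mathfrak u^\perp$, the orthogonal space for the Killing form. Hence $\zeta\perp[\mathfrak u,\mathfrak u]$. Thus $\zeta\in\mathfrak b+\sum c_\alpha f_\alpha$, where the $f_\alpha$ are the negative simple root vectors.

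The space $\mathfrak u+[\zeta,\mathfrak u]$ contains the coroot of each $\alpha$ with $c_\alpha\ne0$. It has dimension $N+1$, so there is only one such $\alpha$. Therefore $\zeta$ lies in the parabolic subalgebra $\mathfrak b+\mathbb Cf_\alpha$, and $g$ lies in the corresponding subgroup. So $\xi$ lies in this subalgebra too. It is proper because the rank is at least two, contradicting fullness. ∎

**Proof of Theorem 3.** By Lemma 2.1 we may assume that $\xi$ is full. Write $[\xi,\xi']=\alpha\xi+\beta\xi'$.

*Case 1: $\beta\ne0$.* Rescale $\xi$ so that $\beta=1$. Solve $g'g^{-1}=-\xi'$ with $g(x_0)=1$. Then $(\mathrm{Ad}_g^{-1}\xi)'=-\alpha\,\mathrm{Ad}_g^{-1}\xi$. So $\xi=\mu(x)\mathrm{Ad}_gH$, where $H=\xi(x_0)$ and $\mu'=-\alpha\mu$.

The operator $\mathrm{ad}\,\xi$ has eigenvalue $1$ on $\xi'+\alpha\xi$. Hence $1/\mu(x)$ is always an eigenvalue of $\mathrm{ad}\,H$, which forces $\mu=1$ and $\alpha=0$.

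The curve $v=g^{-1}g'=-\mathrm{Ad}_g^{-1}\xi'$ now satisfies $[H,v]=v$. Its values generate a subalgebra $\mathfrak n$, graded by $\mathrm{ad}\,H$ and generated in degree one. Since $\xi\in H+\mathfrak n$, we have $\mathfrak g=\mathfrak d(\mathfrak n)$.

Suppose $\mathfrak n$ is not abelian, and put $r=k-1$. By Lemma 3.2, $V_r(v)$ is abelian. Apply Lemma 3.1 to the components of the bracket $\Lambda^2\mathfrak n_1\to\mathfrak n_2$. Each nonzero component has rank at least $2r$, and $\dim\mathfrak n_2=1$ if $\dim\mathfrak n_1=2r$. Since $\dim\mathfrak n\le2r+2$, the graded dimensions are
$$(2r,1),\qquad(2r+1,1)\qquad\text{or}\qquad(2r,1,1).$$
The first two give $\mathfrak h_{2r+1}$ and $\mathfrak h_{2r+1}\oplus\mathbb C$.

In the third, suppose $r\ge2$. Each $X\in\mathfrak n_1$ then commutes with two elements of $\mathfrak n_1$ whose bracket spans $\mathfrak n_2$. The Jacobi identity gives $\mathfrak n_3=0$, a contradiction. So $r=1$ and $\mathfrak n=\mathfrak e_4$.

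*Case 2: $\beta=0$ and $\alpha\ne0$.* Rescale so that $[e_2,e_1]=2e_1$. Then $\mathfrak g$ is perfect, and differentiating gives $[e_3,e_1]=2e_2$.

Suppose $k\ge3$. The Jacobi identity gives $[e_2,e_3]\equiv-2e_3$ modulo $V_2$, so $V_3\cong\mathfrak{sl}_2$. Differentiating again gives $[e_1,e_4]\equiv0$ and $[e_2,e_4]\equiv-2e_4$ modulo $V_3$. Thus $e_4$ is a highest weight vector of weight $-2$ in the finite-dimensional module $\mathfrak g/V_3$, which is impossible.

So $k=2$ and $d\le5$. By the Levi decomposition, the perfect algebras of these dimensions are $\mathfrak{sl}_2$ and $\mathfrak{sl}_2\ltimes\mathbb C^2$.

*Case 3: $\alpha=\beta=0$.* By Lemma 3.3, $\mathfrak g$ is nilpotent. If it is not abelian, it has a quotient $\mathfrak h_{2r+1}$ with $r\ge1$. There, by (GP), $V_{r+1}$ has dimension $r+1$ and does not contain the centre. If it were a subalgebra, it would project to an isotropic subspace of dimension $r+1$ in $\mathbb C^{2r}$. Hence $k\le r$. Since $2r+1\le d\le2k+1$, we conclude that $\mathfrak g=\mathfrak h_{2k+1}$. ∎

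**Remark.** Sections 2 and 3 also hold for real analytic data, with $\mathbb R$ in place of $\mathbb C$. Lemmas 3.1 and 3.3 follow by complexification, and the other arguments are unchanged.

## 4. Proof of Theorem 1

Put $k=m-1\ge l=n-1$.

### 4.1. Types 1 and 2

Let $l=0$. By Proposition 2.3 we may take $u$ to be a coordinate, independent of $y$, on the one-dimensional space $\exp V_k\backslash G$. Then $u_y=R$, where $R\,\partial_u$ is the infinitesimal action of $\beta(y,J)$ on this space.

Here $d=k+1$. So $\mathfrak g$ is $\mathbb C^m$, $\mathfrak d(\mathbb C^{m-1})$ or $\mathfrak{sl}_2$, by Theorem 3 if $d\geq3$ and trivially otherwise. The action is respectively by translations, by affine maps (Lemma 3.2), or by projective maps. This gives the three forms of $R$. The $f_i$ are independent because, for full $\xi$, no fixed nonzero vector lies in every $V_k$.

Conversely, every equation of type 1 has the integral $J=t$. Let $L$ be the monic differential operator in $x$ whose kernel is spanned by the $f_i$. An integral $I$ is given respectively by $Lu$, by $D_x\log Lu$, and by the Schwarzian derivative of $u$ in $x$.

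The case $k=l=1$ is type 2. These equations come from an arbitrary three-dimensional Lie algebra with two generating curves.

From now on $k\geq2$ and $l\geq1$. For each algebra in Theorem 3 we determine all data and compute their equations from (2). By Propositions 2.2 and 2.3, this proves both directions of Theorem 1, including the orders.

### 4.2. Two preliminary formulas

Let $\mathfrak g=\mathfrak d(\mathfrak n)$, and let $v,w$ correspond to $\xi,\eta$ as in Lemma 3.2. For $a$ as in (2), the logarithmic derivative of $aa_0$ lies in $v+\mathbb CH$. Factor $aa_0$ as an element of $\exp\mathfrak n$ times a dilation, rename the first factor $a$, and do the same for $b$. Then $a,b\in\exp\mathfrak n$ satisfy
$$a^{-1}a'=\sum_j\lambda(x)^jv_j,\qquad b^{-1}b'=\sum_j\mu(y)^jw_j,\tag5$$
with $\lambda,\mu\ne0$ arbitrary. Moreover $u$ is the class of $a^{-1}b$ in
$$\exp V_{k-1}(v)\backslash\exp\mathfrak n/\exp V_{l-1}(w)\quad\text{modulo dilations}.\tag6$$
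Here $v=v_1$, and $w=w_1$ unless $l=1$.

Next let $v,w$ be full in a vector space $W$. Let $c(x,y)\in W$ satisfy $c_x\in\mathbb Cv$ and $c_y\in\mathbb Cw$. Put
$$\psi=\psi^*(c),\qquad\phi=\phi^*(c),\qquad\chi=\phi_y+\vartheta\phi.$$
Differentiating the expansions of $c$ and $w^{(q)}$ in the basis $v,\dots,w^{(q-1)}$ gives
$$\psi_y=A\phi,\qquad\phi_x=B\psi,\qquad\vartheta_x=-AB,\qquad\chi_x=(B_y+\vartheta B)\psi=C\psi.\tag7$$
By (GP), $AB\neq0$.

### 4.3. Types 3 and 4

If $\mathfrak g=W$ is abelian, take $v=\xi$, $w=\eta$, $(p,q)=(k+1,l)$ and $c=b-a$. Then $u=\psi$, and (7) gives type 3.

If $\mathfrak g=\mathfrak d(W)$, take $(p,q)=(k,l)$ and $c=b-a$. The double cosets in (6) have coordinates $\psi,\phi$, both of weight one. So $u=\log(\phi/\psi)$, and (7) gives type 4.

### 4.4. Types 5, 6 and 7

Write the Heisenberg group as $W\times\mathbb C$, where $\dim W=2r$, with product
$$(c,\tau)(\tilde c,\tilde\tau)=(c+\tilde c,\ \tau+\tilde\tau+\omega(c,\tilde c)).$$
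Let $Z=(0,1)$. Suppose $V_r(v)$ is Lagrangian. Differentiation gives $\omega(v^{(i)},v^{(j)})=0$ for $i+j\le2r-2$. Since $V_{r+1}(v)$ is not isotropic, we can rescale $v$ so that $\omega(v^{(r-1)},v^{(r)})=1$. When $V_r(w)$ is Lagrangian, we normalise $w$ similarly, with the value $-1$.

Suppose $a^{-1}a'=\lambda v$ and $b^{-1}b'=\mu w$. Then $a^{-1}b=(c,\tau)$ satisfies
$$c_x=-\lambda v,\qquad c_y=\mu w,\qquad\tau_x=\omega(c_x,c),\qquad\tau_y=\omega(c,c_y).$$
Split $c=\alpha+\beta$ with $\alpha\in V_r(v)$ and $\beta\in V_r(w)$, and put $S=\tau-\omega(\alpha,\beta)$. Since $\omega(\alpha,\alpha_x)=\psi^2$ and $\omega(\alpha,c_x)=\omega(\alpha,\alpha_y)=0$, we obtain
$$S_x=\psi^2-\omega(\beta,\beta_x),\qquad S_y=\omega(\beta,c_y+\alpha_y).\tag8$$
If $V_r(w)$ is also Lagrangian, this becomes
$$S_x=\psi^2,\qquad S_y=\phi^2,\tag9$$
and then (7) gives $A=B$.

**Type 5: $\mathfrak g=\mathfrak h_{2r+1}$ and $k=l=r$.** Take $\xi=v+\zeta Z$ full. By (GP), $V_r(\xi)$ does not contain $Z$, so $V_r(v)$ is Lagrangian.

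Define $\pi(x)\in W$ by $2\omega(\pi,v^{(i)})=-\zeta^{(i)}$ for $0\le i<2r$. Differentiating shows that $\pi'\in V_{2r-1}(v)^\perp=\mathbb Cv$. So $\pi$ lifts to a curve $a_0$ with $a_0^{-1}a_0'\in\mathbb C\xi$. The corresponding gauge transform is $v+(\zeta+2\omega(\pi,v))Z=v$.

We may thus take $\xi=v$ and likewise $\eta=w$. Any such pair is a datum. Since $(c,\tau)=(\alpha,0)(0,S)(\beta,0)$, we have $u=S$. Equations (7) and (9) give type 5.

**Type 6: $\mathfrak g=\mathfrak d(\mathfrak h_{2r+1})$, $k=r+1$ and $l=r$.** First let $r\ge2$. By Lemma 3.2, the data are the full curves $v,w$ with $V_r(v)$ and $V_{r-1}(w)$ isotropic. Among $w,\dots,w^{(r-1)}$, the only pairing that can be nonzero is $\kappa$. The equation $\phi^*(c_y)=0$ shows that the coefficient of $w^{(r-2)}$ in $c$ is $-\chi$. Hence
$$(c,\tau)=(\alpha,0)\,(\phi w^{(r-1)},T)\,(\beta-\phi w^{(r-1)},0),\qquad T=S-\kappa\phi\chi.$$
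So $\phi,T$ are coordinates on the double cosets in (6), of weights $1,2$, and $u=T/\phi^2$.

We claim that
$$T_x=\psi^2-2\kappa C\phi\psi,\qquad T_y=-\kappa\chi^2+\gamma\phi\chi+E\phi^2\tag{10}$$
for some functions $\gamma,E$ of $(x,y)$. The first formula follows from (7), (8) and $\omega(\beta,\beta_x)=\kappa(\phi\chi_x-\chi\phi_x)$.

For the second, regard $T$ as a function of $(x,y,c,\tau)$. It is invariant under right multiplication by $\exp\mathbb Cw$, so $T_y$ may be computed with $(c,\tau)$ fixed. It is therefore a quadratic form in $c$. Differentiating the invariance of $T$ in $y$ shows that this form is invariant under translations by $V_r(v)+V_{r-2}(w)$. So it depends only on $\phi$ and $\chi$. Where $\phi=0$ we have $\alpha_y=0$ and $\beta\in V_{r-1}(w)$. There $S_y=0$ and $T_y=-\kappa\chi^2$, which proves (10).

Now let $r=1$. Lemma 3.2 allows the second curve to be $w-\kappa(y)Z$, with $\kappa$ arbitrary. By (5), this adds $-\kappa\mu^2$ to $\tau_y$. Here $\chi=\mu$, $C=0$ and $T=S$, and (10) follows directly from (8) with this extra term.

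In both cases, compare $T_{xy}$ with $T_{yx}$ using (7). The values of $\psi,\phi,\chi$ are independent. The coefficient of $\psi\chi$ gives $\gamma B=0$, so $\gamma=0$. The coefficient of $\psi\phi$ gives
$$EB=A-(\kappa C)_y+\kappa C\vartheta.$$
Put $P=\psi/\phi$ and $Q=\chi/\phi$. Then (10) gives the stated formulas for $u_x$ and $u_y$, and $P_y=A+\vartheta P-PQ$ gives the formula for $u_{xy}$.

**Type 7: $\mathfrak g=\mathfrak d(\mathfrak h_{2r+1}\oplus\mathbb C)$ and $k=l=r+1$.** By Lemma 3.2, the data are the full curves $(v,f)$ and $(w,\bar f)$ with $V_r(v)$ and $V_r(w)$ Lagrangian. The extra coordinate $\rho$ of $a^{-1}b$ satisfies $\rho_x=-\lambda f$ and $\rho_y=\mu\bar f$. The double cosets in (6) have coordinates $z=\rho-\ell(c)$ and $S$, of weights $1$ and $2$.

Differentiating the definition of $\ell$ gives $\ell_x=-\psi_0\psi^*$ and $\ell_y=-\phi_0\phi^*$. Hence
$$z_x=\psi_0\psi,\qquad z_y=\phi_0\phi .$$
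Equality of the mixed derivatives gives $(\psi_0)_y=A\phi_0$ and $(\phi_0)_x=A\psi_0$. So $h$ exists.

Take $u=h-z^2/S$. By (9), $u_x=P^2$ and $u_y=Q^2$, where
$$P=\psi_0-z\psi/S,\qquad Q=\phi_0-z\phi/S.$$
Differentiating gives $P_y=(A-\psi\phi/S)Q$. Since $(P-\psi_0)(Q-\phi_0)=(h-u)\psi\phi/S$, this is type 7.

### 4.5. Type 8

Here $k=l=2$. Realise $\mathfrak d(\mathfrak e_4)$ by the group acting on cubic polynomials by
$$\Gamma(\tau)\mapsto\lambda^3\Gamma\big((\tau-\sigma)/\lambda\big)+\pi(\tau),\qquad\deg\pi\le2.$$
Then $\mathfrak n_1=\langle\partial_\tau,\tau^2\rangle$. After rescaling and reparametrising, the full curves are $v=\partial_\tau-3x\tau^2$ and $w=\partial_\tau-3y\tau^2$. The algebras $\langle H,v\rangle$ and $\langle H,w\rangle$ stabilise $x\tau^3$ and $y\tau^3$.

So we may take for $u$ an invariant of the pair $(a\cdot x\tau^3,\ b\cdot y\tau^3)$. Let $\Gamma$ be the difference of these cubics. It has leading coefficient $x-y$. A generic cubic is a sum of two cubes, uniquely up to order, so we can define $u$ by
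$$\Gamma=(x-u)(\tau-\tau_1)^3+(u-y)(\tau-\tau_2)^3 .$$
By (5), $\Gamma_x=(\tau-\sigma(x))^3$ and $\Gamma_y=-(\tau-\bar\sigma(y))^3$ for some functions $\sigma,\bar\sigma$.

Put $\delta=\tau_2-\tau_1$, $\sigma=\tau_1+P\delta$ and $\bar\sigma=\tau_2-Q\delta$. For $K(s)=(\tau-s)^3$, Hermite interpolation reads
$$K(\sigma)=(1-3P^2+2P^3)K(\tau_1)+(3P^2-2P^3)K(\tau_2)+\delta P(1-P)^2K'(\tau_1)-\delta P^2(1-P)K'(\tau_2).$$
The same formula holds for $\bar\sigma$, with $1-Q$ in place of $P$. Comparing coefficients in $\Gamma_x$ and $\Gamma_y$ gives $u_x=3P^2-2P^3$, $u_y=3Q^2-2Q^3$, and
$$(x-u)(\tau_1)_y=-\delta(1-Q)Q^2,\qquad(u-y)(\tau_2)_y=\delta(1-Q)^2Q.$$
Since $\sigma_y=0$, we have $\delta P_y=-(1-P)(\tau_1)_y-P(\tau_2)_y$. Substituting in $u_{xy}=6P(1-P)P_y$ gives type 8.

### 4.6. Type 9

Here $k=l=2$, and $G$ is the group of area-preserving affine maps of the plane. Let $e,h,f$ be the standard basis of $\mathfrak{sl}_2$, and let $\varepsilon$ be the first basis vector of $\mathbb C^2$.

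Only Case 2 of Theorem 3 yields non-solvable algebras, so we may assume $[\xi',\xi]=2\xi$. The pair $(\xi,\xi')$ is conjugate to $(e,h)$. Indeed, this holds for its projection to $\mathfrak{sl}_2$. A translation then carries $\xi'$ to $h$, and the $2$-eigenspace of $\mathrm{ad}\,h$ is $\mathbb Ce$.

Thus $\xi=\mathrm{Ad}_{a_0}e$ and $\xi'=\mathrm{Ad}_{a_0}h$, which means that
$$a_0^{-1}a_0'\in-f+c(x)\varepsilon+\mathbb Ce .$$
The proper subalgebras surjecting onto $\mathfrak{sl}_2$ are the stabilisers of points, and the only point fixed by $\xi'$ is $a_0\cdot0$. Hence such a curve is $2$-admissible exactly when $c\neq0$.

For $a$ as in (2), the plane curve $\gamma=aa_0\cdot0$ satisfies $\det(\gamma',\gamma'')=-c^2$. The algebra $\mathrm{Ad}_aV_2$ stabilises the point $\gamma(x)$ and its tangent line. Define $\bar\gamma(y)$ from $b$ in the same way. Reparametrise $x$ and $y$ so that $\det(\gamma',\gamma'')=1$ and $\det(\bar\gamma',\bar\gamma'')=-1$. Put
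$$\rho=\bar\gamma-\gamma,\qquad\alpha=\det(\gamma',\rho),\qquad\beta=\det(\bar\gamma',\rho),\qquad\delta=\det(\gamma',\bar\gamma').$$
The quantity $u^3=\alpha\beta/\delta$ is an invariant of the two points and tangent lines, so we may use it to define $u$.

Write $\gamma''=\lambda\gamma'+\rho/\alpha$ and $\bar\gamma''=\mu\bar\gamma'-\rho/\beta$. Then
$$\alpha_x=\lambda\alpha,\quad\beta_y=\mu\beta,\quad\alpha_y=\beta_x=\delta,\quad\delta_x=\lambda\delta-\beta/\alpha,\quad\delta_y=\mu\delta-\alpha/\beta.$$
With $P=\alpha/u^2$ and $Q=\beta/u^2$, these give
$$3u_x=P+P^{-2},\qquad3u_y=Q+Q^{-2},\qquad P_y=\frac{P(Q-2Q^{-2})}{3u}.$$
This is type 9, and the proof of Theorem 1 is complete. ∎

## 5. Proof of Theorem 2

Take a datum with $k\ge l\ge2$ and with $\xi,\eta$ full. By Theorem 3, $\mathfrak g$ has a solvable subalgebra $\mathfrak g_1$ of codimension one, and $\mathfrak g_1$ has a one-dimensional ideal $\mathfrak z$. Indeed, the solvable algebras in the list have complete flags of ideals, over $\mathbb R$ as well as $\mathbb C$. In the remaining case, take for $\mathfrak g_1$ a Borel subalgebra of $\mathfrak{sl}_2$ together with the translations, and for $\mathfrak z$ its invariant line of translations.

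Write $\mathfrak g_1=\ker\epsilon$, and rescale so that $\epsilon(\xi)=\epsilon(\eta)=1$. Then $\xi'$ is full in $\mathfrak g_1$, and $V_i(\xi')=V_{i+1}(\xi)\cap\mathfrak g_1$. The same holds for $\eta'$. So their images in $\mathfrak g_1/\mathfrak z$ form a datum with indices $(k-1,l-1)$. Let $\tilde U$ and $\tilde F$ belong to this datum. Its equation has orders $(m-1,n-1)$.

Regard $U$ and $\tilde U$ as functions of $(x,y,g)$, with $g\in\exp\mathfrak g_1$ near the identity. Both are killed by $E_2,\dots,E_k,\bar E_2,\dots,\bar E_l$, which span a distribution of corank two on this group. The ideal $\mathfrak z$ kills $\tilde U$, but by (GP) it does not kill $U$. So $x,y,U,\tilde U$ are independent.

The functions $U_x$ and $\tilde U_x$ are killed by all these fields except $E_k$, which kills neither. The symmetric statement holds for $U_y$, $\tilde U_y$ and $\bar E_l$. Therefore $x,y,U,\tilde U,U_x,U_y$ are independent, and $u=U$, $\tilde u=\tilde U$ satisfy a system
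$$\tilde u_x=\Psi(x,y,u,\tilde u,u_x),\qquad\tilde u_y=\bar\Psi(x,y,u,\tilde u,u_y),\qquad\Psi_{u_x}\bar\Psi_{u_y}\ne0.\tag{11}$$

By this independence, $D_y\Psi=D_x\bar\Psi=\tilde F$ holds identically modulo (1) and (11). So for each solution $u$ of (1), the system (11) is completely integrable, and its one-parameter family of solutions satisfies $\tilde u_{xy}=\tilde F$. Solving (11) for $u_x,u_y$ gives the same conclusion in the other direction. Thus (11) is a Bäcklund transformation with one-dimensional fibres.

If $m=n$, then $m-2$ such steps lead to an equation with orders $(2,2)$ and solvable Vessiot algebra. The theorem of Anderson and Fels quoted in §1 supplies the last step to the wave equation. ∎

## References

- [AF1] I. M. Anderson and M. E. Fels, *Symmetry reduction of exterior differential systems and Bäcklund transformations for PDE in the plane*, Acta Appl. Math. 120 (2012).
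- [AF2] I. M. Anderson and M. E. Fels, *Bäcklund transformations for Darboux integrable differential systems*, arXiv:1108.5443.
- [AFV] I. M. Anderson, M. E. Fels and P. Vassiliou, *Superposition formulas for exterior differential systems*, Adv. Math. 221 (2009), 1910–1963.
- [As] B. Ashley, *Transformation groups and the method of Darboux*, Ph.D. thesis, Utah State University, 2021.
- [D] G. Darboux, *Leçons sur la théorie générale des surfaces*, vol. II.
- [Ga] E. Gau, *Sur l'intégration des équations aux dérivées partielles du second ordre par la méthode de M. Darboux*, J. Math. Pures Appl. (6) 7 (1911), 123–240.
- [Gos] R. Gosse, *De l'intégration des équations $s=f(x,y,z,p,q)$ par la méthode de M. Darboux*, Ann. Fac. Sci. Toulouse (3) 12 (1920), 107–180.
- [Gou] E. Goursat, *Recherches sur quelques équations aux dérivées partielles du second ordre*, Ann. Fac. Sci. Toulouse (2) 1 (1899).
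- [K] O. V. Kaptsov, *On the Goursat classification problem*, Program. Comput. Softw. 38 (2012), 102–104.
- [L] E. Lainé, *Sur une équation de la forme $s=p\varphi(x,y,z,q)$ intégrable par la méthode de Darboux*, C. R. Acad. Sci. Paris (1926).
- [S1] S. Ya. Startsev, *On Bäcklund transformations preserving the Darboux integrability of hyperbolic equations*, Lobachevskii J. Math. 44 (2023), 1929–1937; arXiv:2609.06217.
- [S2] S. Ya. Startsev, *On Darboux integrable equations with non-autonomous first-order integrals*, Theoret. Math. Phys. (2025).
- [S3] S. Ya. Startsev, *A new family of Darboux integrable partial differential equations*, arXiv:2608.27709.
- [V] E. Vessiot, *Sur les équations aux dérivées partielles du second ordre intégrables par la méthode de Darboux*, J. Math. Pures Appl. 18 (1939) and 21 (1942).
- [ZS] A. V. Zhiber and V. V. Sokolov, *Exactly integrable hyperbolic equations of Liouville type*, Russian Math. Surveys 56 (2001), 61–101.
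- [ZY] A. V. Zhiber and A. M. Yur'eva, *Special class of Liouville-type hyperbolic equations*, J. Math. Sci. (2019).
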